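# The price of anarchy in network creation games, with and without quality of service

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove new upper bounds on the price of anarchy in the quality-of-service network creation games of Cord-Landwehr, Mäcker and Meyer auf der Heide, for every price function. When the longest and shortest available edge lengths have bounded ratio, the worst-case price of anarchy of both the SUM-game and the MAX-game is $2^{\sqrt{2\log_2 n}\pm O(\log\log n)}$. The upper and lower bounds are new even for the classical games with one edge length. In particular, the constant price of anarchy conjecture for the SUM-game of Fabrikant et al. is false.

## 1. Model and results

There are $n\ge3$ players, who form the vertices of a network. A player may buy an undirected edge to any other player, choosing its length $x\in[\check\beta,\hat\beta]$, where $\check\beta>0$, and paying $p(x)$. The price function $p$ is positive and nonincreasing. A player's cost is its spending plus the sum (SUM-game) or the maximum (MAX-game) of its distances to the other players. The social cost is the sum of all costs. The price of anarchy (PoA) is the worst ratio between the social cost of a pure Nash equilibrium and the optimal social cost.

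Put
$$\rho=\hat\beta/\check\beta,\qquad f(t)=\min_x\,\bigl(p(x)+tx\bigr).$$
As in [3], we assume that these minima are attained. Let $x^*$ be the largest minimizer of $p(x)+x$. The *classical* games [4, 5] have the single length $1$, at price $\alpha$. We write $\log$ for $\log_2$.

### Previous results

For general price functions, [3, Theorem 2.7] gives $\mathrm{PoA}=O(\min\{n,(p(x^*)+x^*)/\check\beta\})$ in the SUM-game. For the MAX-game, [3, Theorem 3.5] states the bound $O(n^{1/3})$. We show in Section 3 that this second bound fails for some price functions.

In the classical SUM-game, the PoA is constant for $\alpha=O(n^{1-\varepsilon})$ [4] and for $\alpha>(1+\varepsilon)n$ [2]. The best general upper bound is $2^{O(\sqrt{\log n})}$, due to Demaine et al. [4]. The PoA has long been conjectured to be constant for all $\alpha$ (see [2, 4]).

In the classical MAX-game, the best upper bound is $O(2^{2\sqrt{\log n}})$ [4, 7]. Schlegel [8] recently proved the lower bound $2^{\sqrt{\log n}-O(\log\log n)}$ for infinitely many $n$. He asks for the correct constant in the exponent, and whether the SUM-game has unbounded PoA at some price $\alpha=Cn$. We answer both questions.

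### New results

For $L\ge1$, define
$$h=\sqrt{\log^2L+2\log n}-\log L,\qquad \Psi(n,L)=(h+2)\,2^h L .$$
Note that $h\le\sqrt{2\log n}$ and $h\log L\le\log n$.

**Theorem 1.** For every price function and every $L\ge1$:

* (a) In the SUM-game, $\mathrm{PoA}=O(nf(1)/f(n))$. If $L\ge nx^*/f(n)$, then also $\mathrm{PoA}=O(\Psi(n,L))$.
* (b) In the MAX-game, $\mathrm{PoA}=O(n)$. If $L\ge\hat\beta/(f(1)\ln n)$, then also $\mathrm{PoA}=O(\Psi(n,L)\log n)$.

Since $f(n)\ge\max\{f(1),n\check\beta\}$, the first bound in (a) implies the SUM bound of [3]. The second gives $\mathrm{PoA}\le n^{o(1)}x^*/\check\beta$, in which the price $p(x^*)$ no longer appears.

**Theorem 2.** Put $Q=2^{\sqrt{2\log n}}$. For all sufficiently large $n$:

* (a) The classical SUM-game with $\alpha=0.073\,n$ has a strict Nash equilibrium whose social cost is $\Omega(Q/\sqrt{\log n})$ times the optimum.
* (b) The classical MAX-game with $\alpha=1$ has $\mathrm{PoA}=\Omega(Q)$.

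For the classical games, in the worst case over $\alpha$, the bounds compare as follows.

| Game | Previous lower | New lower | New upper | Previous upper |
|---|---|---|---|---|
| SUM | $\Omega(1)$ | $\Omega(Q/\sqrt{\log n})$ | $O(Q\sqrt{\log n})$ | $2^{O(\sqrt{\log n})}$ |
| MAX | $2^{\sqrt{\log n}-O(\log\log n)}$ | $\Omega(Q)$ | $O(Q\log^{3/2}n)$ | $O(2^{2\sqrt{\log n}})$ |

**Corollary 3.** In either game, the supremum of the PoA over all price functions on $[\check\beta,\hat\beta]$ is

* $2^{\sqrt{2\log n}\pm O(\log\log n)}$ if $\rho\le(\log n)^{O(1)}$;
* $\Theta(\min\{n,\rho\})$ if $\rho\ge n^{\varepsilon}$ for a fixed $\varepsilon>0$.

*Proof.* For the upper bounds, apply Theorem 1 with $L=\rho$ for SUM and $L=\max\{1,\rho/\ln n\}$ for MAX. Theorem 2 transfers to any interval by setting $p(\hat\beta)=\alpha\hat\beta$ and making shorter edges prohibitively expensive. The last lower bound is Proposition 4. ∎

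We do not close the polylogarithmic gaps, nor determine the exact order for intermediate $\rho$.

## 2. Proof of Theorem 1

We use the shortest-path-tree argument of [1, 3] and the ball-growth scheme of [4]. The improvement comes from choosing the endpoints of new edges at random. As a result, the radius roughly doubles in each step instead of quadrupling.

**Normalization.** In the SUM-game, divide all costs by $n$ and put $\sigma=f(n)/n$. In the MAX-game put $\sigma=f(1)$. Then divide all lengths and prices by $\sigma$. Both games now have a *reference edge* whose length and price sum to $1$.

In any connected network, charge each vertex its distance cost and half the price of its shortest incident edge. The distance cost is at least half the length of that edge, so the charge is at least $1/2$. Hence the optimum is at least $n/2$.

Fix an equilibrium and let $\Delta$ be its diameter. Every edge has price at most $1$, since otherwise its owner would replace it by a reference edge. Fix a shortest-path tree. A player could drop all its non-tree edges and have distance cost at most $2\Delta$. The social cost is therefore at most $n+2n\Delta$, and its ratio to the optimum is at most $2+4\Delta$. It remains to bound $\Delta$.

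**The first bounds.** In the MAX-game, buying reference edges to everybody shows that $\Delta\le n$. In the SUM-game, buying a direct edge of length $x^*$ shows that $d(u,v)\le f(1)$ in the original units. Thus $\Delta\le nf(1)/f(n)$, and this last quantity is at least $1$.

**Edge lengths.** In a SUM equilibrium, an edge $uv$ of original length $x$ satisfies $d(u,v)=x$, since otherwise it could be deleted. If $x>x^*$, shortening it to $x^*$ gains at least $x+p(x)-f(1)>0$. Hence $x\le x^*$.

Put $\kappa=2$ for SUM and $\kappa=2\ln n$ for MAX. Under the hypotheses on $L$, all edges have normalized length at most $\kappa L$.

**Ball growth.** Let $N(r)$ be the minimum size of a closed ball of radius $r$. We claim that if $r\ge0$, $t\ge\kappa L$, $R=2r+4t$ and $\Delta>2R$, then
$$n/2\ \ge\ N(R)\ \ge\ (t/\kappa)\,N(r).\tag{1}$$

The first inequality holds because there are two disjoint balls of radius $R$. For the second, choose a ball $B=B(v,R)$ of size $N(R)$. Call $w$ *far* if $d(v,w)\ge r+2t$.

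For far $w$, let $w'$ be the first vertex at distance at least $r+2t$ from $v$ on a shortest $v$–$w$ path. Then $d(v,w')\le r+3t$, so $B_w:=B(w',r)\subseteq B$. A reference edge from $v$ to any vertex of $B_w$ reduces $d(v,w)$ by at least $2t-1\ge t$. A uniformly random vertex of $B$ lies in $B_w$ with probability at least $N(r)/N(R)$.

*SUM.* At least $n/2$ vertices are far. One random reference edge therefore reduces the distance cost by at least $tN(r)/(2N(R))$ in expectation. Its price is at most $1$, which proves (1).

*MAX.* Sample $\lceil(N(R)/N(r))\ln n\rceil\le\kappa N(R)/N(r)$ vertices of $B$ independently. Each $B_w$ is missed with probability at most $1/n$, so some sample meets every $B_w$. The eccentricity of $v$ exceeds $R$, so reference edges to this sample reduce it by at least $t$. This proves (1).

**Iteration.** Put $t_i=\kappa L2^i$ and $r_i=2it_i$, so that $r_{i+1}=2r_i+4t_i$. Let $k=\lceil h\rceil+1$. If $\Delta>2r_k$, then (1) gives
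$$n/2\ge L^k2^{k(k-1)/2}\ge2^{h\log L+h^2/2}=n,$$
a contradiction. Hence $\Delta\le2r_k\le16\kappa\Psi(n,L)$. ∎

## 3. Wide intervals of lengths

**Proposition 4.** In either game, some linear price function on $[1,\rho]$ has $\mathrm{PoA}\ge\min\{n,\rho\}/3$.

*Proof.* As in [3, Theorem 2.9], take a complete graph with all lengths equal to $\rho$.

For SUM, let $p(x)=1+\rho-x$. Consider the spending of $u$ on edges to $v$, plus $d(u,v)$. Under any strategy of $u$, this is at least $\rho$ if $v$ owns the edge $uv$, and at least $\rho+1$ otherwise. The current strategy attains all these bounds.

For MAX, let $p(x)=1/n+(\rho-x)/(n-1)$. A player owning $j$ edges has cost $\rho+j/n$. To obtain eccentricity $e<\rho$, it must buy $n-1$ edges of length at most $e$, and its cost becomes at least $\rho+(n-1)/n$. If its eccentricity stays at least $\rho$, it can save money only by losing a neighbor. Its eccentricity is then at least $\rho+1$.

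So the complete graph is an equilibrium in both games. Comparison with a star of unit lengths gives a ratio of at least $n\rho/(\rho+2n)$. ∎

For $\rho=n$, this contradicts the $O(n^{1/3})$ bound stated in [3]. The proof of [3, Lemma 3.4] needs shortest paths to meet every distance layer of width $x$, which can fail when edges are longer than $x$.

## 4. A base graph

Both parts of Theorem 2 use the following graph. It is a variant of the Hanoi graphs of Lavrov, Loh and Messegué [6] in which the branching number grows with the scale.

**Lemma 5.** Let $k\ge1$, $t_0\ge2$ and $D=2^{k+1}-1$. There is an unweighted graph $G$ of diameter $D$ and maximum degree at most $t_0+3k$, with
$$\log|V(G)|=k^2/2+(k+1)\log t_0+O(k).$$
It has a set $T$ of $t_02^k$ *terminals*, pairwise at distance $D$. Put $\delta(v,w)=D-d_G(v,w)$. For every vertex $v$, every $x>0$ and uniformly random $w\in T$,
$$\Pr[\delta(v,w)\ge x]\le\frac8{t_0x},\qquad \mathbb E\,\delta(v,w)\le\frac{8(k+1)}{t_0}.\tag{2}$$

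*Proof.* We construct graphs $G_i$ of diameter $D_i=2^{i+1}-1$. Each has a set $T_i$ of size $t_02^i$ and a further vertex $o_i$, such that the vertices of $T_i\cup\{o_i\}$ are pairwise at distance $D_i$. Start with $G_0=K_{t_0+1}$.

To form $G_{i+1}$, take copies of $G_i$ indexed by $a\in\{0,\dots,2|T_i|\}$. Choose a map $\pi$ from the indices to $T_i$ that is two-to-one on the nonzero indices. For all $a\ne b$, add an edge between $(a,\pi(b))$ and $(b,\pi(a))$. Put
$$o_{i+1}=(0,o_i),\qquad T_{i+1}=\{(b,o_i):b\ne0\}.$$
The diameter is at most $2D_i+1=D_{i+1}$. Every exit of copy $a$ is at distance $D_i$ from $(a,o_i)$ within that copy, so the distinguished vertices are pairwise at distance $D_{i+1}$.

Take $G=G_k$ and $T=T_k$. There are $\prod_{i=0}^k(t_02^i+1)$ vertices, and each step raises degrees by at most $3$.

We claim that if $\pi(a)\ne\pi(b)$, then
$$d_{G_{i+1}}\bigl((a,v),(b,o_i)\bigr)=d_{G_i}(v,\pi(b))+1+D_i.\tag{3}$$
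The direct route has this length. Conversely, consider a path visiting the copies $a=a_0,\dots,a_m=b$ in turn. Its last segment has length at least $D_i$. If $\pi(a_{j-1})\ne\pi(a_{j+1})$ for some $j$, the segment in copy $a_j$ has length at least $D_i\ge d_{G_i}(v,\pi(b))$. Otherwise the values $\pi(a_j)$ alternate, which forces $\pi(a_1)=\pi(b)$. The first segment then has length at least $d_{G_i}(v,\pi(b))$. This proves (3).

Let $P_i(x)$ be the maximum over $v$ of the probability in (2), computed in $G_i$. For a uniformly random nonzero $b$, the vertex $\pi(b)$ is uniform in $T_i$. So (3) gives
$$P_{i+1}(x)\le P_i(x)+1/(t_02^i).$$
Also $P_0(x)\le1/t_0$, and $P_i(x)=0$ if $D_i<x$.

For $x\le1$ we obtain $P_k(x)\le3/t_0$. For $1<x\le D$, let $j$ be maximal with $D_j<x$. Then $2^{j+2}>x$, and $P_k(x)\le2/(t_02^j)\le8/(t_0x)$. Summing over $x=1,\dots,D$ bounds the expectation. ∎

## 5. The MAX-game: proof of Theorem 2(b)

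We apply Schlegel's method of subdividing a bipartite double cover [8] to the graph of Lemma 5, with $t_0=129$.

Replace each vertex of $G$ by two adjacent twins, and each edge by a $K_{2,2}$. Every edge now lies in a triangle. Any two vertices are therefore joined by walks of both parities of length at most $D+1$. So the bipartite double cover $H$ of this graph has diameter at most $D+1$.

Replace each edge of $H$ by one or more paths of length two. Each *middle* vertex buys its two edges, and the *original* vertices of $H$ buy nothing. This realizes every $n$ above a threshold of size $2^{k^2/2+O(k)}$. We may thus take $k\ge\sqrt{2\log n}-O(1)$.

By parity, every edge of $H$ has an endpoint within $H$-distance $D$ of any given original vertex. All eccentricities in the network are therefore at most $2D+2$. Original vertices have cost at most $2D+2$, and middle vertices have cost at most $2D+4$.

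Suppose $u$ deviates and buys edges to $y_1,\dots,y_j$. We may assume $1\le j\le2D+3$. At most $2j+2\le4j$ vertices of $G$ underlie $u,y_1,\dots,y_j$. By (2) and a union bound, there is a terminal $w$ for which the largest value $\eta$ of $\delta(\cdot,w)$ on these vertices is less than $j/4$. As $\eta$ is an integer,
$$\eta<D,\qquad 2\eta\le\max\{0,j-2\}.$$

Let $s$ be a middle vertex whose two neighbors lie over $w$. Before the deviation, $s$ is at distance at least $2(D-\eta)+1$ from each of $u,y_1,\dots,y_j$.

* If $u$ is original, its new cost is at least $j+2(D-\eta)+1\ge2D+2$.
* If $u$ is a middle vertex and $j\ge2$, its new cost is at least $j+2(D-\eta)+2\ge2D+4$.
* If $u$ is a middle vertex and $j=1$, then $\eta=0$, and some vertex other than $u$ is at distance at least $2D+2$ from $y_1$. Indeed, take $s$ if $y_1$ is a middle vertex, and otherwise take an original vertex over $w$ on the appropriate side of $H$. The new cost is at least $2D+4$.

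So the network is an equilibrium. Its diameter is at least $2D$, so its social cost is at least $nD$. A star costs at most $3n$, and $D=\Omega(Q)$. ∎

## 6. The SUM-game: proof of Theorem 2(a)

The network will consist of *hubs*, which buy nothing, and *buyers*, which come in triangles. Almost all distances will be $2D+O(1)$, with the $O(1)$ term controlled by a random relation between hubs. Under this relation a buyer wants edges to exactly five hubs and one other buyer. A small bias then makes the prescribed six edges its unique best choice, given its one incoming edge.

### 6.1 Two lemmas

Put $y=2^{-1/20}$ and $c=0.073$, and define $q$ by $(1-q)^5=y$.

**Lemma 6.** On integers $s,t\ge0$ and $0\le\nu\le5t+5$, the function
$$\Phi(s,t,\nu)=y^s+y^{3s+\nu}+c(s+t)$$
has its unique minimum at $(5,1,10)$. All other values are larger by at least an absolute constant $\gamma>0$.

*Proof.* The function strictly decreases in $\nu$. For $\nu=5t+5$ and $e=3s+5t+5$, it equals
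$$\Bigl(y^s+\tfrac{2c}5s\Bigr)+\Bigl(y^e+\tfrac c5e\Bigr)-c.$$
We have
$$y^5(1-y)=0.0286\ldots<\tfrac{2c}5=0.0292<y^4(1-y)=0.0296\ldots$$
So the first bracket is uniquely minimized at $s=5$. Since $y^{20}=1/2$, the second is uniquely minimized at $e=25$. The gap exists because $\Phi\to\infty$ as $s+t\to\infty$. ∎

For odd $m$, let $\Pi=\mathbb F_2^m\setminus\{0\}$, so that $|\Pi|\equiv1\pmod3$. The *lines* of $\Pi$ are the triples with sum zero. Two points lie on exactly one line, and each point lies on $r=(|\Pi|-1)/2$ lines. Let $b$ be the number of lines.

A *block* is a product $\ell\times\ell'$ of two lines. A *cross* in a block is the union of one of its rows and one of its columns. For $E\subseteq\Pi^2$, let $\varphi(E)$ count the blocks $B$ for which $E\cap B$ is exactly a cross in $B$.

**Lemma 7.** There is an absolute constant $\theta_0>0$ with the following property. For all large odd $m$, put $\theta=\theta_0/b^2$. Then there is a random set $F\subseteq\Pi^2$ that is always a union of blocks, has a transposition-invariant law, and satisfies
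$$\bigl|\Pr[F\cap E=\emptyset]-(1-q)^{|E|}(1-\theta\varphi(E))\bigr|\le\theta^2\qquad\text{for all }E\subseteq\Pi^2.$$

*Proof.* To a signed measure on the subsets of a $3\times3$ array, associate the function that sends $E$ to the total weight of the subsets disjoint from $E$. By Möbius inversion this is a linear bijection. The product measure of density $q$ has strictly positive weights and corresponds to $E\mapsto(1-q)^{|E|}$.

Multiply the values on the nine crosses by $1-\theta_0$. For small $\theta_0$, the result still corresponds to a probability measure. This measure is invariant under row permutations, column permutations and transposition.

Form $F_0$ by using this measure on one uniformly random block, and including every other cell independently with probability $q$. Then
$$\Pr[F_0\cap E=\emptyset]=(1-q)^{|E|}(1-\theta\varphi(E)).$$

Let $F$ be the union of the blocks contained in $F_0$. Each cell lies in $r$ blocks that pairwise meet only in that cell. At most nine of them meet the special block outside that cell. Hence
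$$\Pr[F\ne F_0]\le|\Pi|^2(1-q^8)^{r-9}\le\theta^2$$
for large $m$. ∎

We fix a large odd $m$, so that $\theta$ is a sufficiently small constant, and then take $n$ large. **The constants in all terms $O(\theta)$ and $O(\theta^2)$ below are absolute.** Constants in size estimates may depend on $m$.

### 6.2 The network

Take $G,T,D$ from Lemma 5 with $t_0=\lceil8(k+1)\theta^{-2}\rceil$, where $k$ is maximal subject to $|V(G)|\,|T|^{20}\le n$. Then $\log n=k^2/2+k\log k+O(k)$. Consequently $|T|=n^{o(1)}$, $|T|/\log n\to\infty$, and
$$D=\Theta(Q/\sqrt{\log n}),\qquad D/|T|\le\theta^2,\qquad \mathbb E_{w\in T}\,\delta(v,w)\le\theta^2\ \text{ for all }v.\tag{4}$$

**Clusters and gadgets.** The hubs are partitioned into *clusters*, each a copy of $\Pi$. Each cluster has a *home* in $T\cup\{*\}$, which is also the home of its hubs. The clusters are listed below.

A *gadget* is specified by five lines in five distinct clusters, with the three points of each line ordered. It has three new buyers $u_1,u_2,u_3$. Buyer $u_i$ buys an edge to the $i$th point of each line, and an edge to $u_{i+1}$ (indices modulo 3). The network has no other edges.

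For a buyer $u$, let $H(u)$ be its five hub neighbors, and let $H^+(u)$ be the fifteen hubs of its gadget. We will ensure that

$$\text{distinct gadgets use distinct sets of five clusters.}\tag{5}$$

**Friendship.** Put $\Lambda=\lceil\theta^{-2}\rceil$ and make the following independent random choices.

* For each cluster $C$ and each home $h$ other than its own, choose a uniform label $\lambda(C,h)\in[\Lambda]$.
* For each unordered pair $\{(h,\lambda),(h',\lambda')\}$ with distinct homes $h,h'$ and labels $\lambda,\lambda'\in[\Lambda]$, choose a copy $F_{h\lambda,h'\lambda'}$ of $F$. Let $F_{h'\lambda',h\lambda}$ be its transpose.

Hubs $x\in C$ and $x'\in C'$ with distinct homes $h,h'$ are *friends* if
$$(x,x')\in F_{h\,\lambda(C,h'),\ h'\,\lambda(C',h)}.$$
Hubs with the same home are never friends.

**Channels.** A *channel* with *destination* $w(\tau)=w\in T$ is a tuple $\tau=(h,\lambda,\ell;\,w,\lambda',\ell')$, where $h\ne w$ is a home, $\lambda,\lambda'$ are labels, and $\ell,\ell'$ are lines of $\Pi$. If $\ell\times\ell'\subseteq F_{h\lambda,w\lambda'}$, then:

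* its *tails* are the copies of $\ell$ in the clusters $C$ with home $h$ and $\lambda(C,w)=\lambda$;
* its *heads* are the copies of $\ell'$ in the clusters $C'$ with home $w$ and $\lambda(C',h)=\lambda'$.

Otherwise it has no tails or heads. If $h\in T$, exchanging the two halves of the tuple gives the *reverse* channel $\bar\tau$, with heads and tails exchanged.

For each $w\in T$ we add a *default* channel $\tau_w$ with destination $w$. It has no tails and no reverse, and every line in a cluster with home $w$ is one of its heads.

Let $A_x(\tau)=1$ if the hub $x$ lies on a tail of $\tau$, and $A_x(\tau)=0$ otherwise. Since $F$ is a union of blocks, for every hub $x'$ with home in $T$,

$$x,x'\text{ are friends}\iff x'\text{ lies on a head of some }\tau\text{ with }A_x(\tau)=1.\tag{6}$$

**The list of clusters.** A *memory* is a function $\mu$ from the channels to $\{0,1,2\}$ with $\sum_\tau\mu(\tau)\le4$, such that any two distinct channels of value $2$ are reverses of each other. Write $e_\tau$ for the indicator function of $\tau$.

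For each $v\in V(G)$ and each memory $\mu$, create a *class* $(v,\mu)$ consisting of $M$ clusters with home $*$. Here $M\ge4$ is a constant with $\binom{M-1}3\ge3b|\Pi|M$.

For each $w\in T$, create $\lceil n^{1/4}\rceil$ or $\lceil n^{1/4}\rceil+1$ clusters with home $w$. Choose these numbers so that the total number of hubs is congruent to $n$ modulo 3. The sets of channels and clusters do not depend on the random choices.

**Potentials.** For a class $Z=(v,\mu)$ and a hub $x$ of $Z$, put
$$z_Z(\tau)=\delta(v,w(\tau))+\mu(\tau),\qquad z_x(\tau)=\max\{z_Z(\tau),A_x(\tau)\}.$$
For a hub $x$ with home $w\in T$, put $z_x(\tau)=D+1$ if $w(\tau)=w$, and $z_x(\tau)=A_x(\tau)$ otherwise.

Let $X_\tau$ be the set of hubs with the largest possible value, $z_x(\tau)=D+2$. These are the hubs of the classes $(w(\tau),\mu)$ with $\mu(\tau)=2$.

**Joins.** Let $\ell$ be a line in a cluster $C$, and let $Z$ be a class not containing $C$. To *join* $\ell$ to $Z$, create one gadget for each $x\in\ell$ and each hub $x'$ of $Z$. This gadget uses $\ell$, a line through $x'$, and lines in three further clusters of $Z$. Order the lines so that $x$ and $x'$ have a common buyer. Then every point of $\ell$ is at distance $2$ from every hub of $Z$.

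We make the following joins, each at most once.

* **(J1)** Join a line $\ell$ in a class $(v,\mu)$ to another class $Z'=(v',\mu')$ whenever $d_G(v,v')\le1$ and $\|z_x-z_{x'}\|_\infty\le1$ for all $x\in\ell$ and all hubs $x'$ of $Z'$.
* **(J2)** Join every head of every channel $\tau$ to every class $(w(\tau),\mu)$ with $\mu(\tau)=2$.

For fixed $C$ and $Z$, at most $3b|\Pi|M$ gadgets are needed. By the choice of $M$, we can greedily give them distinct sets of clusters. The set of clusters also determines $C$ and $Z$, so (5) holds.

There are $O(|T|^2)$ channels and $O(|T|^8)$ memories, and each line is joined to $O(|T|^9)$ classes. The number of vertices created so far is thus
$$O\bigl(|V(G)|\,|T|^{17}+n^{1/4}|T|^{10}\bigr)=O(n/|T|^3).$$

**Residents.** Before making the random choices, fix for each $w\in T$ a list of $n$ possible gadgets on distinct five-element sets of clusters with home $w$. For large $n$ there are enough such sets.

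Add the first $J$ gadgets from every list, with $J$ as large as possible without exceeding $n$ vertices. Their buyers are the *residents*. Then add fewer than $|T|$ further listed gadgets to reach exactly $n$ vertices. Property (5) still holds, and all but at most $n/|T|^2$ vertices are residents.

We write $\mathbb E_a$ for the average over residents $a$, and $d$ for distance in the finished network.

### 6.3 Distances

The results of this subsection hold for every outcome of the random choices.

**Lemma 8.** If the home of the hub $x$ is not $w(\tau)$, then $d(x,X_\tau)=2(D+2-z_x(\tau))$.

*Proof. Lower bound.* We show that the potentials of two hubs in one gadget differ by at most $1$ in every coordinate. This is immediate for hubs in the same class and for hubs with the same home in $T$. For (J1) it holds by definition.

For (J2), let $x$ lie on a head of a channel $\sigma$ with destination $w$. Let $x'$ lie in a class $(w,\mu)$ with $\mu(\sigma)=2$, and consider any coordinate $\tau$.

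* If $w(\tau)=w$, then $z_x(\tau)=D+1$ and $D\le z_{x'}(\tau)\le D+2$.
* If $w(\tau)\ne w$, then $\delta(w,w(\tau))=0$. Both values lie in $\{0,1\}$ unless $\mu(\tau)=2$. In that case $\tau=\bar\sigma$, so $z_x(\tau)=1$ and $z_{x'}(\tau)=2$.

Consecutive hubs on a path belong to a common gadget and are at least two steps apart. The lower bound follows.

*Upper bound.* Suppose $z_x(\tau)<D+2$. It suffices to find a hub with home $*$ at distance $2$ from $x$ whose $\tau$-coordinate is larger by one.

First let $x$ have home $h\in T$. If $A_x(\tau)=0$, then (J2) joins a line through $x$ to $(h,\,2e_{\tau_h}+e_\tau)$. If $A_x(\tau)=1$, then $x$ lies on a head of $\bar\tau$, which is joined to $(h,\,2e_{\bar\tau}+2e_\tau)$. The hubs of these classes have $\tau$-coordinates $1$ and $2$, respectively.

Now let $x$ lie in $Z=(v,\mu)$. For $i\in\{1,2\}$, define $\mu_i(\tau)=i$ and $\mu_i(\sigma)=\max\{\mu(\sigma)-1,0\}$ for $\sigma\ne\tau$. Each $\mu_i$ is a memory, because its sum is at most $4$ and only $\tau$ can have value $2$.

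* Suppose $z_x(\tau)=z_Z(\tau)$. If $\mu(\tau)<2$, take $Z'=(v,\mu_{\mu(\tau)+1})$. Otherwise $v\ne w(\tau)$, and we take $Z'=(v',\mu)$, where $v'$ is a neighbor of $v$ closer to $w(\tau)$. In both cases $\|z_Z-z_{Z'}\|_\infty\le1$, so (J1) joins every line of $Z$ to $Z'$.
* Otherwise $z_Z(\tau)=0$ and $x$ lies on a tail $\ell$ of $\tau$. Take $Z'=(v,\mu_2)$. The $\tau$-coordinate is $1$ on $\ell$ and $2$ on $Z'$, and all other coordinates differ by at most $1$. So (J1) joins $\ell$ to $Z'$.

In each case the hubs of $Z'$ have $\tau$-coordinate $z_x(\tau)+1$. ∎

Call $w\in T$ *ordinary* for a hub $x$ if $w$ is not its home and $z_x(\tau)=A_x(\tau)$ for all channels $\tau$ with destination $w$.

**Lemma 9.** Let $x'$ be a hub with home $w\in T$, and let $x$ be a hub with another home. Then
$$2D+6-2\max_{w(\tau)=w}z_x(\tau)\ \le\ d(x,x')\ \le\ 2D+6.$$
If $w$ is ordinary for $x$, then $d(x,x')=2D+4$ when $x,x'$ are friends, and $d(x,x')=2D+6$ otherwise.

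*Proof.* If $x'$ lies on a head of $\tau$, it is at distance $2$ from every hub of $X_\tau$. Hence $d(x,x')\le2D+6-2z_x(\tau)$. The default channel and (6) give the upper bounds.

On any path from $x$ to $x'$, let $x''$ be the first hub with home $w$. It is reached through a gadget of type (J2). So $x''$ lies on a head of some $\tau$ with destination $w$, and the preceding hub lies in $X_\tau$. By Lemma 8, the path up to $x''$ has length at least $2D+6-2z_x(\tau)$.

If $w$ is ordinary for $x$, this bound equals $2D+6-2A_x(\tau)$. The whole path can then be shorter than $2D+6$ only if $x''=x'$ and $A_x(\tau)=1$. By (6), $x$ and $x'$ are friends in that case. ∎

In particular, the network has diameter at most $4D+14$.

Let $[\,\cdot\,]$ denote an indicator. For a resident $a$, a hub $x$ and a buyer $u$, define
$$g_x(a)=[x\text{ has a friend in }H(a)]+[x\text{ has a friend in }H^+(a)],$$
$$g_u(a)=\max\Bigl\{\max_{x\in H(u)}g_x(a)-1,\ \max_{x\in H^+(u)}g_x(a)-2\Bigr\}.$$
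Thus $0\le g_x\le2$ and $g_u\le1$.

**Lemma 10.** Every vertex $v$ satisfies $\mathbb E_a\bigl|d(v,a)-(2D+7-g_v(a))\bigr|=O(\theta^2)$.

*Proof.* For a buyer $u$ and any vertex $v$ outside its triangle,
$$d(v,u)=\min\{1+d(v,H(u)),\ 2+d(v,H^+(u))\}.\tag{7}$$
Let $x$ be a hub, and let $a$ be a resident whose hubs have home $w$. If $w$ is ordinary for $x$, then (7) and Lemma 9 give $d(x,a)=2D+7-g_x(a)$ exactly.

If $x$ has its home in $T$, all other terminals are ordinary for $x$. The average error is therefore $O(D/|T|)$.

If $x$ lies in a class $(v_0,\mu)$, then $w$ is ordinary unless $\delta(v_0,w)\ge1$ or $w$ is one of the at most four destinations occurring in $\mu$. By Lemma 9, the error is always $O(1+\delta(v_0,w))$. The average error is therefore $O(\mathbb E_w\delta(v_0,w)+1/|T|)$.

By (4), the lemma holds for hubs. For a buyer $u$, apply (7) with $v=a$ and add the errors of its fifteen hubs. The at most three residents in its own triangle contribute $O(D/n)$. ∎

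### 6.4 Fixing the random choices

For disjoint sets $S,N$ of hubs and a resident $a$, define:

* $I_1(a)$, the indicator that there is no friendship between $S$ and $H(a)$;
* $I_2(a)$, the indicator that there is no friendship between $S$ and $H^+(a)$, and none between $N$ and $H(a)$;
* $\chi(S,N)$, the number of lines, over all clusters, with one point in $S$ and two in $N$.

**Lemma 11.** For some outcome of the random choices, all disjoint $S,N$ with $|S|+|N|\le205$ satisfy
$$\mathbb E_aI_1=y^{|S|}+O(\theta^2),\qquad \mathbb E_aI_2=y^{3|S|+|N|}\bigl(1-5\theta\chi(S,N)\bigr)+O(\theta^2).$$

*Proof.* Fix $S$ and $N$, and let $W$ be the set of homes of their hubs. Let $a$ be a buyer in a listed gadget at a terminal $w\notin W$.

Consider the pairs $(C,C')$ in which the cluster $C$ meets $S\cup N$ and $C'$ is one of the five clusters of this gadget. With probability $1-O(1/\Lambda)$, the labels $\lambda(C,w)$ are distinct, and for each $h\in W$ the five labels $\lambda(C',h)$ are distinct. Conditional on such labels, different pairs $(C,C')$ use independent copies of $F$.

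Let $\ell'$ be the gadget's line in $C'$, and let $x'\in\ell'$ be the neighbor of $a$. The event $I_2(a)=1$ says that, for each pair $(C,C')$, the corresponding copy of $F$ avoids
$$E=\bigl((S\cap C)\times\ell'\bigr)\cup\bigl((N\cap C)\times\{x'\}\bigr).$$
A block meets $E$ in a cross exactly when its second line is $\ell'$ and its first line has one point in $S$ and two in $N$. Summing over the pairs gives
$$\sum|E|=5(3|S|+|N|),\qquad \sum\varphi(E)=5\chi(S,N).$$
By Lemma 7, $\Pr[I_2(a)=1]$ has the value claimed for $\mathbb E_aI_2$. For $I_1$, the sets to be avoided are $(S\cap C)\times\{x'\}$, which contain no cross. So $\Pr[I_1(a)=1]=y^{|S|}+O(\theta^2)$.

Now fix a possible value $1\le J\le n$. For each $w\in T\setminus W$, average $I_i$ over the buyers of the first $J$ gadgets at $w$. These averages are independent for different $w$, because they depend on disjoint sets of labels and copies of $F$. By Hoeffding's inequality, their mean deviates from its expectation by more than $\theta^2$ with probability at most $2\exp(-2\theta^4(|T|-205))$. The terminals in $W$ contribute only $O(1/|T|)$.

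There are $n^{O(1)}$ choices of $S,N,J,i$, and $|T|/\log n\to\infty$. A union bound completes the proof. ∎

Fix such an outcome.

### 6.5 The network is a strict equilibrium

Set $\alpha=cn$ and divide all costs by $n$, so that each edge costs $c$. Non-residents form at most a $|T|^{-2}$ fraction of the vertices, and the diameter is $O(D)$. Averaging distances over residents alone therefore changes the estimates below by $O(D/|T|^2)=O(\theta^2)$.

**Hubs.** Suppose a hub $x$ buys a nonempty set of edges. Its distance to $a$ falls by at most
$$\sum_v\max\{0,\ d(x,a)-d(v,a)-1\},$$
where $v$ ranges over the endpoints of the new edges. Since $g_x\ge0$ and $g_v\le2$, Lemma 10 bounds the average of each term by $\Pr_a[g_v(a)=2]+O(\theta^2)$.

This probability is zero if $v$ is a buyer. If $v$ is a hub, it is $1-y+O(\theta^2)$, by Lemma 11 with $S=\{v\}$. Since $1-y<0.035<c$, the deviation strictly raises the cost of $x$.

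**Buyers.** Let $u$ be a buyer. Let $u^-$ be the buyer that buys an edge to $u$, and let $u^+$ be the third buyer of the gadget. Consider any strategy in which $u$ buys edges to a set $S$ of $s$ hubs and to $t$ buyers. Let $\Gamma$ be the resulting neighborhood of $u$, which includes $u^-$, and put
$$N=\Bigl(\bigcup_{\text{buyers }v\in\Gamma}H(v)\Bigr)\setminus S.$$
Then $|N|\le5t+5$.

For every resident $a$,
$$\max_{v\in\Gamma}g_v(a)\le2-I_1(a)-I_2(a),\tag{8}$$
with equality if $S\ne\emptyset$. Indeed, if $I_1=0$, then $I_2=0$ and both sides equal $2$. If $I_1=1$ and $I_2=0$, both sides equal $1$. If $I_1=I_2=1$, the hubs in $S$ have $g=0$ and the hubs in $N$ have $g\le1$, so the buyers in $\Gamma$ have $g\le0$.

After its first edge, a shortest path from $u$ uses only edges of the original network. The new distance from $u$ to $a\ne u$ is therefore at least $1+\min_{v\in\Gamma}d(v,a)$, with equality for the prescribed strategy. By (8) and Lemma 10, the cost of the strategy is at least
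$$2D+6+\mathbb E_a(I_1+I_2)+c(s+t)-O(\theta^2)(s+t+1).\tag{9}$$
For the prescribed strategy, (9) is exact up to $O(\theta^2)$. That strategy thus costs at most $2D+8+6c+O(\theta^2)$. Since $40c>2+6c$, every strategy with $s+t>40$ is strictly worse.

For $s+t\le40$, Lemma 11 applies and turns (9) into
$$2D+6+\Phi(s,t,|N|)-5\theta\,y^{3s+|N|}\chi(S,N)-O(\theta^2).\tag{10}$$
The prescribed strategy has $(s,t,|N|)=(5,1,10)$ and $\chi=5$. By Lemma 6, a strategy with any other triple $(s,t,|N|)$ is worse by at least $\gamma-O(\theta)>0$.

It remains to consider $(s,t,|N|)=(5,1,10)$. Here $N$ is the disjoint union of $H(u^-)$ and $H(u')$, where $u'\notin\{u,u^-\}$ is the chosen buyer. Every cluster contains at most two points of $N$, so it contributes at most one line to $\chi$. Hence $\chi\le5$.

If $\chi=5$, then $H(u')$ and $H(u^-)$ occupy the same five clusters. By (5), $u'=u^+$. The set $S$ must then consist of the third points of the gadget's five lines, so $S=H(u)$. This is the prescribed strategy. Every other strategy in this case has $\chi\le4$, and by (10) it is worse by at least $5\theta y^{25}-O(\theta^2)>0$.

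The network is therefore a strict Nash equilibrium. By Lemma 10, its social cost is at least $Dn^2$. A star costs at most $\alpha n+2n^2\le3n^2$. By (4), the ratio is at least
$$D/3=\Omega\bigl(2^{\sqrt{2\log n}}/\sqrt{\log n}\bigr).\qquad∎$$
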